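\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Rexp}{\R_{\exp}}
\newcommand{\Rsin}{\R_{\sin,\exp}}
\newcommand{\Ranexp}{\R_{\an,\exp}}
\newcommand{\Rstar}{\R_{\an^*}}
\newcommand{\Rstarexp}{\R_{\an^*,\exp}}

\begin{document}
\title{Exponential volumes and incompatible o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

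\begin{abstract}
We give an explicit parametric integral in the real exponential field
that generates an o-minimal structure, but is definable in no o-minimal
expansion of the field $\Rstar$ with convergent generalised power series.
Together with one explicit convergent series it defines the integers.
In particular, no o-minimal expansion of $\Rstar$ is closed under taking
volumes, and volumes in the real exponential field are in general not
Pfaffian.

The o-minimality follows from a general criterion: an analytic function
with an asymptotic expansion in exponentials is o-minimal as soon as the
field generated by its exponents is not finitely generated. For a natural
family of series we also find the exact point at which convergent sums and
volumes become incompatible.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A family of sets $A_x\subset\R^n$ that is definable in an o-minimal structure
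gives rise to the function
\[ x\mapsto \mathrm{vol}(A_x). \]
For semi-algebraic families this is a period function, and it is definable in
the o-minimal structure $\Ranexp$. Commelin, Habegger and Huber \cite{CHH}
express exponential periods through volumes in the structure $\Rsin$
generated by $\exp$ and ${\sin}|_{[0,1]}$. They take this as a sign of a
closer link between periods and o-minimality.

This paper studies how the volume functions of $\Rsin$ and $\Rexp$ fit
into o-minimal geometry. It turns out that they conflict with one of its
standard structures. Put
\begin{align}
 V(x)&=\int_0^\infty \frac{\zeta(2+s/2)}{2^s-1}\cdot
        \frac{x^{s-1}}{\Gamma(s)}\md s
   &&(x\geq 1),\label{eq:V}\\
 h(y)&=\sum_{m,n\geq1}2^{-m}n^{-5/2}\,y^{1-2^{-m}n^{-1/2}}
   &&(0\leq y\leq1).\label{eq:h}
\end{align}
The function $h$ is a convergent generalised power series. So it is definable
in the o-minimal structure $\Rstar$ of Van den Dries and Speissegger.

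\begin{thm}[See Section~\ref{sec:concl}]\label{thm:main}\leavevmode
\begin{enumerate}
\item The function $V$ is the volume function of a family of subsets of $\R^5$
 definable without parameters in $\Rsin$. It is also the difference of two
 volume functions in $\Rexp$.
\item The structure $(\Ranexp,V)$ is o-minimal.
\item The set $\Z$ is definable in $(\R,+,\cdot,V,h)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item No o-minimal expansion of $\Rstar$ defines all volume functions of
 $\Rexp$.
\item No o-minimal expansion of $\Rstar$ defines all of its own volume
 functions.
\item The function $V$ is not definable in the Pfaffian closure of $\Rstar$.
 A fortiori it is not definable in the Pfaffian closure of $\R_\an$.
\end{enumerate}
\end{cor}

We describe the background and state three further results.

\subsection{Volume functions}

\begin{defn}\label{defn:int}
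Let $\mathcal{S}$ be an o-minimal expansion of the real field and $I$ an
interval. A \emph{parametric integral in $\mathcal{S}$} is a function
\[ I\to\R,\qquad x\mapsto\int_{\R^n}g(x,y)\md y, \]
where $g$ is definable in $\mathcal{S}$ and the integral converges absolutely
for all $x\in I$. It is a \emph{volume function} if $g$ is the characteristic
function of a set.
\end{defn}

Comte, Lion and Rolin \cite{CLR} showed that the volume functions of $\R_\an$
are definable in $\Ranexp$. Cluckers and Miller \cite{CM} found a class of
functions in $\Ranexp$ that contains them and is stable under integration.
Once exponentials occur in the integrand, one has to leave $\Ranexp$.
Neither the error function nor $\Gamma$ nor $\zeta$ is definable there, see
\cite{DMM97}. Each of the three was later placed in a larger o-minimal
structure \cite{Spe,DS00}. It is thus natural to try to capture volumes by
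enlarging the structure at hand. This problem is studied in general by
Kaiser \cite{Kai}. By Corollary~\ref{cor:main}, it has no solution for
$\Rstarexp$, the structure in which $\zeta$ was first shown to be definable.

\subsection{On o-minimality}
There is no largest o-minimal expansion of the real field. Rolin,
Speissegger and Wilkie \cite{RSW} proved this with Denjoy--Carleman
classes. Further incompatible structures come from solutions of a
differential equation in \cite{RSS} and from generic smooth functions in
\cite{LeG}. In Theorem~\ref{thm:main} one of the two structures is generated
by convergent series and the other by an integral of elementary functions.
We know of no earlier example of this kind.

The second part of Theorem~\ref{thm:main} is a special case of the following
criterion. It assumes neither convergence nor quasi-analyticity.

\begin{thm}[See Section~\ref{sec:crit}]\label{thm:crit}
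Let $f$ be real analytic on a neighbourhood of $[1,\infty)$. Let
$\mu_1>\mu_2>\cdots$ be real numbers and $c_1,c_2,\dots$ non-zero real
numbers. Assume that for all $j\geq0$ and $m\geq1$,
\begin{equation}\label{eq:asymp}
 f^{(j)}(x)=\sum_{n\leq m}c_n\mu_n^j\e^{\mu_nx}+o(\e^{\mu_mx})
 \qquad(x\to\infty).
\end{equation}
If the field $\Q(\mu_1,\mu_2,\dots)$ is not finitely generated, then
$(\Ranexp,f|_{[1,\infty)})$ is o-minimal.
\end{thm}

\subsection{Convergent series and volumes}
The exponents of $h$ have a finite accumulation point. This alone does not
force a conflict with volumes. For $\kappa>1$ let
\[ F_\kappa(x)=\sum_{n\geq0}\frac{(-1)^n}{(2n+1)^\kappa}
   \exp\left(\frac{x}{(2n+1)^\kappa}\right)\qquad(x\geq1). \]
All these functions are definable in $\Rstarexp$.

\begin{thm}[See Section~\ref{sec:threshold}]\label{thm:threshold}\leavevmode
\begin{enumerate}
\item If $1<\kappa\leq2$, then $F_\kappa$ is a parametric integral in $\Rexp$.
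\item If $\kappa>2$, there is a parametric integral $V_\kappa$ in $\Rexp$ such
 that $V_\kappa-F_\kappa$ decays faster than every power of $x$ and changes
 sign at arbitrarily large $x$. If in addition $\kappa\in\Q\smallsetminus\Z$,
 then $(\Ranexp,V_\kappa)$ is o-minimal.
\end{enumerate}
\end{thm}

If convergent series are allowed in the integrand, then every finite
accumulation point leads to oscillation, and one variable of integration is
enough.

\begin{thm}[See Section~\ref{sec:supports}]\label{thm:supports}\leavevmode
\begin{enumerate}
\item Let $S\subset[0,\infty)$ be well-ordered with a finite accumulation
 point. There are convergent series $h_1,h_2$ with exponents in $S$ and a
 continuous function $g$ on $[1,\infty)\times[0,1]$, definable in
 $(\Rexp,h_1,h_2)$, such that $\int_0^1g(x,t)\md t$ changes sign at arbitrarily
 large $x$.
\item Let $\varphi\colon[0,\infty)\to\R$ be bounded and uniformly continuous.
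 There is a continuous function $g$ on $[0,\infty)\times[0,1]$, definable in
 $\Rstarexp$, with
 \[ \int_0^1g(v,t)\md t=\varphi(v)+o(1)\qquad(v\to\infty). \]
\end{enumerate}
\end{thm}

\subsection{Method of proof}
The functions $V(x)$ and $F(x)=\e^xh(\e^{-x})$ have the same asymptotic
expansion in exponentials $\e^{\mu x}$ with $\mu\downarrow0$. Such an
expansion says nothing about terms of size $1/x$. A formula of Ramanujan
turns $V-F$ into a sum over a geometric progression, and we find that
$x(V(x)-F(x))$ approaches a non-constant periodic function of $\log x$.
Fluctuations of this type are classical, see \cite{FGD}.

To write $V$ as a volume we need real integrals for $1/\Gamma$ without
oscillating kernels. In $\Rsin$ we use the path of steepest descent, as in
Temme's book \cite{Tem}. We then remove the sine by writing this path as a
Cauchy integral, an idea that goes back to Siewert and Burniston \cite{SB}.

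For Theorem~\ref{thm:crit}, results of Wilkie and Lion reduce o-minimality to
the finiteness of the set of regular solutions of a system of equations. An
infinite set would give a non-standard solution. We exclude it by counting
differential forms, in the spirit of Ax \cite{Ax} and of Wilkie's valuation
inequality \cite{Wil96}. The principle that a sufficiently transcendental
expansion implies o-minimality appears in the polynomially bounded setting in
\cite{RSS,LeG}. Our source of transcendence is different. Each exponent
$\mu_m$ that is new over the earlier ones gives a derivation of a Hahn field
that singles out the term $\e^{\mu_mx}$.

\subsection{Structure of the paper}
Section~\ref{sec:not} fixes notation. Section~\ref{sec:gamma} treats
$1/\Gamma$, and Section~\ref{sec:ram} compares $V$ with $F$.
Section~\ref{sec:crit} proves the criterion and can be read independently.
Sections~\ref{sec:threshold} and~\ref{sec:supports} contain the proofs of
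Theorems~\ref{thm:threshold} and~\ref{thm:supports}. The main theorem is
assembled in Section~\ref{sec:concl}.

\subsection{Outlook}
Our results concern functions. They do not decide whether some volume of a set
definable without parameters in $\Rsin$ fails to be an exponential period, as
is expected in \cite{CHH}. They also leave open the following.

\begin{question}
Do all volume functions of $\Rsin$ together generate an o-minimal structure?
\end{question}

If they do, then this structure is incompatible with $\Rstar$. It attaches to
certain absolutely convergent series a function other than their sum. Any
construction by means of a quasi-analytic class will have to allow for this.

\section{Notation and preliminaries}\label{sec:not}

\subsection{Definability}
All structures expand the ordered field of real numbers. Definability is with
real parameters unless stated otherwise. The number $\pi$ and the restrictions
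of $\sin$ and $\cos$ to $[0,\pi]$ are definable without parameters in $\Rsin$,
see \cite[Section~2]{CHH}.

Definable functions are parametric integrals. Parametric integrals are stable
under sums and under multiplication by definable functions. A parametric
integral with $g\geq0$ is the volume function of the region under the graph of
$g$. Hence every parametric integral is the difference of two volume
functions.

\subsection{Convergent series}
A \emph{convergent series} is a function on $[0,1]$ of the form
$y\mapsto\sum_{\lambda\in S}c_\lambda y^\lambda$, where $S\subset[0,\infty)$
is well-ordered and $\sum|c_\lambda|R^\lambda<\infty$ for some $R>1$. Such
functions are definable in the expansion $\Rstar$ of $\R_\an$ introduced in
\cite{DS98}.

\begin{thm}[{\cite{DS98,DS00,Spe}}]\label{thm:known}
The structures $\Rstar$ and $\Rstarexp=(\Rstar,\exp)$ are o-minimal. So is the
Pfaffian closure of any o-minimal structure.
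\end{thm}

Suppose that $\Lambda\geq\mu_1>\mu_2>\dots>0$ and $\sum|c_m|<\infty$. Then
$h_c(y)=\sum c_my^{\Lambda-\mu_m}$ is a convergent series, and
\begin{equation}\label{eq:series}
 \sum_m c_m\e^{\mu_mx}=\e^{\Lambda x}h_c(\e^{-x})\qquad(x\geq0).
\end{equation}
So the left hand side is definable in $(\Rexp,h_c)$. It is an entire function
of $x$ and satisfies \eqref{eq:asymp}.

\subsection{Fourier transforms}
We put $\hat g(\xi)=\int_\R g(u)\e^{-i\xi u}\md u$ and denote convolution on
$\R$ by $*$. For $a>0$ let
\[ G(u)=\e^{u-\e^u},\qquad C_a(u)=\frac{a}{\pi(a^2+u^2)}. \]
Then $\hat G(\xi)=\Gamma(1-i\xi)$ and $\hat C_a(\xi)=\e^{-a|\xi|}$. Both decay
exponentially and have no real zeros.

\section{The reciprocal Gamma function}\label{sec:gamma}

For $|\theta|<\pi$ we put
\[ u(\theta)=\theta\cot\theta+i\theta=\frac{\theta}{\sin\theta}\e^{i\theta},
 \qquad
 w(\theta)=u(\theta)-\log u(\theta)
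   =\theta\cot\theta-\log\frac{\theta}{\sin\theta}. \]
On $(0,\pi)$ the derivative $w'=(1-1/u)u'$ does not vanish. Hence $w$ is a
decreasing diffeomorphism from $(0,\pi)$ to $(-\infty,1)$. We denote its
inverse by $\theta(w)$.

\begin{lemma}\label{lem:steepest}
For $s>0$ we have
\[ \frac1{\Gamma(s+1)}=\frac{s^{-s}}{\pi}\int_0^\pi\e^{sw(\theta)}\md\theta. \]
\end{lemma}
\begin{proof}
We use the path $z=su(\theta)$ in Hankel's formula
$1/\Gamma(s+1)=\frac1{2\pi i}\int\e^zz^{-s-1}\md z$. This gives
\[ \frac1{\Gamma(s+1)}=\frac{s^{-s}}{2\pi i}\int_{-\pi}^\pi
 \e^{sw(\theta)}\bigl(\mathrm{d}\log|u(\theta)|+i\md\theta\bigr). \]
The first summand does not contribute because $w$ and $|u|$ are even.
\end{proof}

For $t>0$ and $w<1$ we put
\[ A=t-\log t-w>0,\qquad B=t+\log t+w,\qquad
 k(t,w)=\frac1A+\frac{B}{B^2+\pi^2}. \]
The function $k$ is definable in $\Rexp$ with the parameter $\pi$.

\begin{lemma}\label{lem:cauchy}
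For $w<1$ we have
\[ \int_0^\infty k(t,w)\frac{\mathrm{d}t}{t}=-2\pi\theta'(w),\qquad
 \int_0^\infty|k(t,w)|\frac{\mathrm{d}t}{t}\leq-2\pi\theta'(w)+\log(1+|w|). \]
\end{lemma}
\begin{proof}
Consider $u-\log u-w$ on the closed upper half plane without $0$. It has no
real zero. In the open half plane its imaginary part vanishes exactly on the
curve $u(\theta)$. So its only zero is $u_0=u(\theta(w))$. The residue of
\[ \frac{\mathrm{d}u}{u(u-\log u-w)} \]
at $u_0$ is $1/(u_0-1)=\mathrm{d}\log u_0/\mathrm{d}w$, which has imaginary
part $\theta'(w)$. We integrate this form around the half annulus
$\epsilon\leq|u|\leq R$. The two arcs contribute $O(1/|\log\epsilon|)$ and
$O(1/R)$. With $u=-t$ on the negative axis we obtain
\[ \lim_{\epsilon\to0,\,R\to\infty}\int_\epsilon^R
 \left(\frac1A+\frac1{B+i\pi}\right)\frac{\mathrm{d}t}{t}
 =\frac{2\pi i}{u_0-1}. \]
The real part is the first formula, read as an improper integral.

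It remains to bound the negative part of $k$. We have $k\geq-1/(2\pi)$, and
$A+B=2t$ gives
\[ k=\frac{\pi^2+2tB}{A(B^2+\pi^2)}. \]
Suppose $k<0$. Then $B<0$, hence $t<1+|w|$. Moreover
$\pi^2/2<-tB\leq1+t|w|$, hence $t>1/(1+|w|)$. So the integral of the negative
part is at most $\pi^{-1}\log(1+|w|)$. This proves absolute convergence and the
estimate.
\end{proof}

\begin{proposition}\label{prop:gamma}
There are a function $\Phi(s,t,w)$ definable in $\Rexp$ and a constant $C$ such
that for all $s>0$,
\[ \iint\Phi(s,t,w)\md t\md w=\frac1{\Gamma(s)},\qquad
 \iint|\Phi(s,t,w)|\md t\md w\leq\frac{C\sqrt{1+s}}{\Gamma(s)}. \]
\end{proposition}
\begin{proof}
For $t>0$ and $w<1$ let
\[ \Phi(s,t,w)=\frac{s(s+1)^{-s}}{2\pi^2}\,\e^{(s+1)w}\,\frac{k(t,w)}{t}, \]
and let $\Phi=0$ elsewhere. We have $1/\Gamma(s)=s(s+1)/\Gamma(s+2)$. By
Lemma~\ref{lem:steepest} at $s+1$ and Lemma~\ref{lem:cauchy}, the iterated
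integral of $\Phi$ is $1/\Gamma(s)$. That of $|\Phi|$ exceeds it by at most
\[ s(s+1)^{-s}\e^s\int_{-\infty}^1\e^w\log(1+|w|)\md w. \]
This is $O(\sqrt{1+s}/\Gamma(s))$ by Stirling's formula.
\end{proof}

Let $\beta(z)=\sum_{n\geq0}(-1)^n(2n+1)^{-z}$ be Dirichlet's beta function.

\begin{cor}\label{cor:volume}
The first part of Theorem~\ref{thm:main} holds. Moreover, for $\kappa>0$ the
function
\[ I_\kappa(x)=\int_0^\infty\beta(\kappa s)\frac{x^{s-1}}{\Gamma(s)}\md s \]
is a parametric integral in $\Rexp$.
\end{cor}
\begin{proof}
We insert the formulas
\[ \zeta(\sigma)=\frac1{\Gamma(\sigma)}\int_0^\infty
   \frac{t^{\sigma-1}\md t}{\e^t-1}\quad(\sigma>1),\qquad
 \beta(\sigma)=\frac1{\Gamma(\sigma)}\int_0^\infty
   \frac{t^{\sigma-1}\md t}{2\cosh t}\quad(\sigma>0). \]
Then $V$ and $I_\kappa$ are double integrals of a positive function definable
in $\Rexp$ times two factors $1/\Gamma$. Applying Lemma~\ref{lem:steepest} to
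both factors writes $V$ as a fourfold integral of a positive function
definable without parameters in $\Rsin$.

If we apply Proposition~\ref{prop:gamma} instead, the integrands become
definable in $\Rexp$. The functions $\zeta(2+s/2)/(2^s-1)$ and
$\beta(\kappa s)$ are $O(1+1/s)$. So absolute convergence follows from that of
$\int_0^\infty(1+1/s)(1+s)x^{s-1}\Gamma(s)^{-1}\md s$.
\end{proof}

\section{Comparing the integral with the sum}\label{sec:ram}

\subsection{Ramanujan's formula}
The following identity is discussed in \cite[Chapter~XI]{Har}. We include the
short proof.

\begin{lemma}\label{lem:ram}
For $y>0$ we have
\[ \int_0^\infty\frac{y^{s-1}}{\Gamma(s)}\md s=\e^y+r(y),\qquad
 r(y)=\int_0^\infty\frac{\e^{-yt}\md t}{\pi^2+(\log t)^2}. \]
Moreover $yr(y)=\rho(\log y)$ with $\rho=G*C_\pi$. There is a constant $C$ with
\[ 0<\rho(u)\leq\frac{C}{1+u^2},\qquad\text{and}\qquad
 \hat\rho(\xi)=\Gamma(1-i\xi)\,\e^{-\pi|\xi|}. \]
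\end{lemma}
\begin{proof}
The function $1/\log z-1/(z-1)$ is holomorphic outside $(-\infty,0]$, bounded
near $0$, and tends to $0$ at infinity. Its jump across the cut at $-t$ is
$-2\pi i/(\pi^2+(\log t)^2)$. By Cauchy's formula,
\[ \frac1{\log z}=\frac1{z-1}
   +\int_0^\infty\frac{\mathrm{d}t}{(z+t)(\pi^2+(\log t)^2)}. \]
For $z>1$ we have $1/\log z=\int_0^\infty z^{-s}\md s$. So the two sides of
the first identity have the same Laplace transform, and they agree.

The substitution $yt=\e^v$ gives $yr(y)=\rho(\log y)$. The bound follows from
$1+u^2\leq2(1+v^2)(\pi^2+(u-v)^2)$, and $\hat\rho=\hat G\hat C_\pi$.
\end{proof}

\subsection{The periodic term}
Let $\mu_{m,n}=2^{-m}n^{-1/2}$ and
\[ F(x)=\e^xh(\e^{-x})=\sum_{m,n\geq1}n^{-2}\mu_{m,n}\e^{\mu_{m,n}x}. \]

\begin{proposition}\label{prop:periodic}\leavevmode
\begin{enumerate}
\item The function $V-F$ extends analytically to $(0,\infty)$. It and each of
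 its derivatives are bounded on $[1,\infty)$.
\item There is a continuous function $p$ on $\R$ whose group of periods is
 exactly $\Z$ such that
 \[ 2^u\bigl(V(2^u)-F(2^u)\bigr)=p(u)+o(1)\qquad(u\to\infty). \]
\end{enumerate}
\end{proposition}
\begin{proof}
For $s>0$ we have
$\zeta(2+s/2)/(2^s-1)=\sum_{m,n\geq1}n^{-2}\mu_{m,n}^s$. All terms are
positive, so Lemma~\ref{lem:ram} gives
\[ V(x)-F(x)=\sum_{m,n\geq1}n^{-2}\mu_{m,n}\,r(\mu_{m,n}x). \]
The right hand side is the Laplace transform of a positive measure on
$(0,\infty)$. It is finite for all $x>0$ because the integral \eqref{eq:V}
converges for all $x>0$. This proves~(1).

Put $L=\log2$. Then
\[ 2^u\bigl(V(2^u)-F(2^u)\bigr)
 =\sum_{n\geq1}n^{-2}\sum_{m\geq1}\rho\bigl((u-m)L-\tfrac12\log n\bigr). \]
Let $p(u)$ be the same sum with $m$ running through $\Z$. By the bound on
$\rho$, the inner sum over $\Z$ is continuous and bounded uniformly in $n$ and
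$u$. For fixed $n$, its part with $m\leq0$ tends to $0$ as $u\to\infty$. So $p$
is continuous with period $1$, and the asymptotic formula holds by dominated
convergence. Finally, with $\xi=2\pi/L$,
\[ \int_0^1p(u)\e^{-2\pi iu}\md u
 =\frac1L\,\zeta(2+i\xi/2)\,\Gamma(1-i\xi)\,\e^{-\pi\xi}\neq0. \]
Hence every period $t$ of $p$ satisfies $\e^{2\pi it}=1$.
\end{proof}

\section{A criterion for o-minimality}\label{sec:crit}

Throughout this section $f$, $\mu_m$ and $c_m$ are as in
Theorem~\ref{thm:crit}.

\subsection{Reduction to a finiteness statement}
A zero of a map $g\colon\R^n\to\R^n$ is called \emph{regular} if the Jacobian
matrix is invertible there. We use the following result of Lion, which rests
on Wilkie's theorem of the complement \cite{Wil99}.

\begin{thm}[Lion \cite{Lio}]\label{thm:lion}
For each $n$ let $\mathcal{F}_n$ be an $\R$-algebra of real analytic functions
on $\R^n$ containing the affine functions. Assume that this family is stable
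under partial derivatives, under composition with affine maps, and under
inverting functions without zeros. Assume that every
$g\in(\mathcal{F}_n)^n$ has only finitely many regular zeros, for every $n$.
Then the functions of the family generate an o-minimal structure.
\end{thm}

Let $\sigma(t)=2t/(1+t^2)$. Let $\mathcal{A}_n$ be the $\R$-algebra generated
by the functions
\begin{equation}\label{eq:generators}
 l,\qquad\frac1{1+l^2},\qquad\phi(\sigma(l_1),\dots,\sigma(l_r)),\qquad
 \e^l,\qquad f^{(j)}(1+l^2).
\end{equation}
Here $l,l_1,\dots,l_r$ are affine functions on $\R^n$, the function $\phi$ is
analytic near $[-1,1]^r$, and $j\geq0$. Let $\mathcal{F}_n$ be the
localisation of $\mathcal{A}_n$ at its elements without zeros. This family has
the stability properties of Theorem~\ref{thm:lion}. The structure that it
generates defines all restricted analytic functions, $\exp$, and
$f|_{[1,\infty)}$. Denominators do not affect regular zeros. So
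Theorem~\ref{thm:crit} follows from:

\begin{proposition}\label{prop:finite}
Every $g\in(\mathcal{A}_n)^n$ has only finitely many regular zeros.
\end{proposition}

\subsection{Derivations}
Let $K$ be an ultrapower of $\R$ with respect to a non-principal ultrafilter on
the natural numbers. All real functions extend to $K$. Let $\Oh\subset K$ be
the ring of finite elements. In the rest of this section $O(y)$ and $o(y)$
denote a finite and an infinitesimal multiple of $y$, respectively.

\begin{lemma}\label{lem:derivations}
Let $P\subset K$ be an $\R$-subspace with $K=P\oplus\Oh$. There are an ordered
field $\Hh\supset K$ and, for each $\Q$-linear map $\chi\colon P\to\R$, an
$\R$-linear derivation $D_\chi$ of $\Hh$ such that:
\begin{enumerate}
\item $D_\chi(\e^p)=\chi(p)\e^p$ for $p\in P$;
\item $D_\chi y=O(y)$ for all $y\in\Hh$;
\item $D_\chi\phi(y)=\sum_i(\partial_i\phi)(y)D_\chi y_i$ if $y\in\Oh^r$ and
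 $\phi$ is analytic near the standard part of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every element of $K^\times$ is the product of a unit of $\Oh$ and $\e^p$ for a
unique $p\in P$. So $\exp(P)$ is the image of a section of the valuation
defined by $\Oh$. Let $\Hh$ be the Hahn field of formal sums
$\sum_{p\in P}a_pT^p$ with real coefficients and reverse well-ordered support.
By \cite[Section~3]{DMM94} there is an embedding $K\to\Hh$ of ordered fields
over $\R$ that respects restricted analytic functions and maps $\e^p$ to
$T^p$. On $\Hh$ analytic functions are evaluated by Taylor expansion at the
standard part. We put
\[ D_\chi\Bigl(\sum a_pT^p\Bigr)=\sum\chi(p)a_pT^p. \]
This is a derivation satisfying (1). It does not enlarge supports, which gives
(2). It commutes with infinite sums, which gives (3).
\end{proof}

We denote by $dy$ the map $\chi\mapsto D_\chi y$. Thus $d$ is a derivation with
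values in the $\Hh$-vector space of all maps
$\mathrm{Hom}_\Q(P,\R)\to\Hh$. We call the elements of this space \emph{forms}.

\subsection{Proof of Proposition~\ref{prop:finite}}
Suppose that $g$ has infinitely many regular zeros. Then it has a regular zero
$a\in K^n\smallsetminus\R^n$. We write $g$ in terms of finitely many of the
generators \eqref{eq:generators}. Let $Z\subset K$ be the set of the $l(a)$
for which $\e^l$ occurs. Let $Y\subset K$ be the set of those $1+l(a)^2$ that
are infinite and for which some $f^{(j)}(1+l^2)$ occurs. We choose $J\geq1$
larger than all $j$ that occur, and put $N=J|Y|$.

\medskip\noindent
\textbf{Step 1: the choice of $P$.}
The field $\R(a)$ is not archimedean. Let $X\subset\R(a)$ be the $\R$-span of
$Z$, $Y$ and one infinite element. As $X$ has finite dimension, it meets only
finitely many archimedean classes. Let $b\in X$ be positive and infinite, in
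the smallest possible class. Then $\log b$ is infinite and $o(b)$, so
$\log b\notin X+\Oh$.

We can therefore choose a complement $P$ of $\Oh$ in $K$ that contains $\log b$
and a complement of $X\cap\Oh$ in $X$. For $x\in K$ we write
$x=p(x)+\delta(x)$ with $p(x)\in P$ and $\delta(x)\in\Oh$. If $x\in X$, then
both summands lie in $X$. Choose $z_1,\dots,z_k\in Z$ such that the
$q_i=p(z_i)$ form a basis of the $\Q$-span of $p(Z)$, and put $q_0=\log b$.
Then $q_0,\dots,q_k$ are linearly independent over $\Q$. We apply
Lemma~\ref{lem:derivations} to $P$.

\medskip\noindent
\textbf{Step 2: an upper bound.}
Let $\mathcal{E}$ be the $\Hh$-span of the forms
\begin{align*}
 &\eta(z)=\e^{-z}d(\e^z)-dz &&(z\in Z),\\
 &d\bigl(f^{(j)}(x)\bigr)-f^{(j+1)}(x)\,dx &&(x\in Y,\ 0\leq j<J).
\end{align*}
The map $\eta$ is $\Q$-linear on $K$. It vanishes on $\Oh$ by
Lemma~\ref{lem:derivations}(3). Hence
\begin{equation}\label{eq:upper}
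 \dim\mathcal{E}\leq k+N.
\end{equation}
Modulo $\mathcal{E}$ the chain rule holds at $a$ for each generator occurring
in $g$, and hence for the components of $g$. So
\[ 0=d\bigl(g_i(a)\bigr)\equiv\sum_\nu(\partial_\nu g_i)(a)\,da_\nu
 \pmod{\mathcal{E}}. \]
Since $a$ is regular, all $da_\nu$ lie in $\mathcal{E}$. The set
$K_0=\{y\in K\mid dy\in\mathcal{E}\}$ is a field. We have shown that it
contains $\R(a)$. By the definition of $\mathcal{E}$ it then contains $\e^z$
for $z\in Z$ and $f^{(j)}(x)$ for $x\in Y$, $j<J$. By
Lemma~\ref{lem:derivations}(3) it contains $\e^{\delta(z)}$ for $z\in Z$.
Hence the forms
\begin{equation}\label{eq:old}
 d(\e^{q_0}),\dots,d(\e^{q_k})
\end{equation}
lie in $\mathcal{E}$. They are linearly independent by
Lemma~\ref{lem:derivations}(1). If $N=0$, this contradicts \eqref{eq:upper}.
For $N>0$ we are going to find $N$ more forms.

\medskip\noindent
\textbf{Step 3: divided differences.}
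We divide $Y$ into clusters, two points being in the same cluster if their
difference is infinitesimal. Fix a cluster. We list its points as
$\xi_0,\dots,\xi_{M-1}$, repeating each one $J$ times. Then
$\xi_i=p+\delta_i$ with a common $p\in P\smallsetminus\{0\}$, and the
$\delta_i\in X\cap\Oh$ have a common standard part $\bar\delta$. The pair
$(p,\bar\delta)$ determines the cluster.

The divided differences $f[\xi_0,\dots,\xi_r]$ for $r<M$ are $\R(a)$-linear
combinations of the $f^{(j)}(x)$ with $x\in Y$ and $j<J$. So they lie in
$K_0$, and the forms
\[ \omega_{p,\bar\delta,r}=d\bigl(f[\xi_0,\dots,\xi_r]\bigr)
   -\sum_{i=0}^rf[\xi_0,\dots,\xi_r,\xi_i]\,d\delta_i\qquad(0\leq r<M) \]
lie in $\mathcal{E}$. All clusters together give $N$ forms.

Let $E_{\nu,r}(t_0,\dots,t_r)$ be the $r$-th divided difference of
$t\mapsto\e^{\mu_\nu t}$. It is an entire function, and
\[ E_{\nu,r}(t,\dots,t)=\frac{\mu_\nu^r\e^{\mu_\nu t}}{r!},\qquad
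 \partial_iE_{\nu,r}(t_0,\dots,t_r)=E_{\nu,r+1}(t_0,\dots,t_r,t_i). \]
By the mean value theorem, an $r$-th divided difference is $1/r!$ times the
$r$-th derivative at a point between the nodes. We apply this to the remainder
in \eqref{eq:asymp}. With $\delta=(\delta_0,\dots,\delta_r)$ we get, for
every $m\geq1$,
\begin{align*}
 f[\xi_0,\dots,\xi_r]
  &=\sum_{\nu\leq m}c_\nu\e^{\mu_\nu p}E_{\nu,r}(\delta)+o(\e^{\mu_mp}),\\
 f[\xi_0,\dots,\xi_r,\xi_i]
  &=\sum_{\nu\leq m}c_\nu\e^{\mu_\nu p}\partial_iE_{\nu,r}(\delta)
    +o(\e^{\mu_mp}).
\end{align*}
We apply $D_\chi$ to the first line. By Lemma~\ref{lem:derivations}(2) the
error term remains $o(\e^{\mu_mp})$, and $D_\chi\delta_i$ is finite. By
Lemma~\ref{lem:derivations}(3) the terms containing $D_\chi\delta_i$ cancel in
$\omega_{p,\bar\delta,r}$. So for all $\chi$ and $m$,
\begin{equation}\label{eq:omega}
 \omega_{p,\bar\delta,r}(\chi)
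 =\sum_{\nu\leq m}c_\nu\,\chi(\mu_\nu p)\,\e^{\mu_\nu p}E_{\nu,r}(\delta)
  +o(\e^{\mu_mp}).
\end{equation}

\medskip\noindent
\textbf{Step 4: new exponents.}
Choose an $\R$-linear map $\lambda\colon P\to\R$ with $\lambda(p(x))\neq0$ for
all $x\in Y$. Let $L_0\subset\R$ be the field generated by these numbers and
by $\lambda(q_0),\dots,\lambda(q_k)$. Put $L_m=L_0(\mu_1,\dots,\mu_m)$.
Subfields of finitely generated fields are finitely generated. So by our
hypothesis there are infinitely many $m$ with $\mu_m\notin L_{m-1}$.

For such an $m$ choose an $L_{m-1}$-linear map $\tau\colon\R\to\R$ with
$\tau(1)=0$ and $\tau(\mu_m)=1$, and let $\chi_m=\tau\circ\lambda$. For
$p\in p(Y)$ we have
\[ \chi_m(q_i)=0,\qquad\chi_m(\mu_\nu p)=0\quad(\nu<m),\qquad
 \chi_m(\mu_mp)=\lambda(p). \]
Hence the forms \eqref{eq:old} vanish at $\chi_m$, and \eqref{eq:omega} gives
\begin{equation}\label{eq:entries}
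 \omega_{p,\bar\delta,r}(\chi_m)=\frac{c_m\lambda(p)}{r!}\,\e^{\mu_mp}
 \bigl(\mu_m^r\e^{\mu_m\bar\delta}+o(1)\bigr).
\end{equation}

\medskip\noindent
\textbf{Step 5: a determinant.}
We take $N$ such indices $m$ and claim that the $N\times N$ matrix
\eqref{eq:entries} is invertible. The factors $c_m$ and $\lambda(p)/r!$ can be
removed from the columns and rows. We group the rows into blocks according to
the value of $p$.

In the Laplace expansion along these blocks, each way of distributing the
columns among the blocks contributes $\e^q$ times a finite element. Here
$q\in P$ is the sum of the products $\mu_mp$, where $p$ belongs to the block
that receives column $m$. By the rearrangement inequality, exactly one
distribution maximises $q$. It gives the largest $\mu_m$ to the block with the
largest $p$, the next ones to the next block, and so on. Positive elements of
$P$ are infinite. So all other contributions are $o(\e^q)$ for this maximal
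$q$.

Up to sign, the standard part of the coefficient of this $\e^q$ is a product
of real determinants
\[ \det\bigl(\mu_m^r\e^{\mu_m\bar\delta}\bigr)_{(\bar\delta,r),\,m}\,, \]
one for each block. A non-zero function
$t\mapsto\sum_{\bar\delta}Q_{\bar\delta}(t)\e^{\bar\delta t}$ with real
polynomials $Q_{\bar\delta}$ of degree less than $M_{\bar\delta}$ has fewer
than $\sum M_{\bar\delta}$ real zeros, by Rolle's theorem. As the $\mu_m$ are
distinct, none of these determinants vanishes. This proves the claim.

Now consider a linear relation between the forms \eqref{eq:old} and the
$\omega_{p,\bar\delta,r}$. Evaluating it at our $N$ maps $\chi_m$ shows that
the latter do not occur. So the relation is trivial, and
$\dim\mathcal{E}\geq k+1+N$. This contradicts \eqref{eq:upper}. We have proved
Proposition~\ref{prop:finite} and Theorem~\ref{thm:crit}. \qed

\section{The threshold}\label{sec:threshold}

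We prove Theorem~\ref{thm:threshold}. Fix $\kappa>1$ and put
\[ a=\pi\Bigl(\frac\kappa2+1\Bigr),\qquad b=\pi\Bigl(\frac\kappa2-1\Bigr),
 \qquad H(v)=\frac{\e^{v/\kappa}}{2\kappa\cosh(\frac\pi2\e^{v/\kappa})},
 \qquad Q=G*H. \]
The functions $x\mapsto Q(\log x)$ and $x\mapsto(Q*C_c)(\log x)$ for $c>0$ are
parametric integrals in $\Rexp$.

\begin{lemma}\label{lem:remainder}
We have $x(I_\kappa(x)-F_\kappa(x))=R(\log x)$, where
\[ R(u)=\frac1{2\pi}\int_\R\hat Q(\xi)\,
   \frac{\e^{-a|\xi|}+\e^{b|\xi|}}2\,\e^{i\xi u}\md\xi. \]
\end{lemma}
\begin{proof}
For a finite sum $Z(s)=\sum\gamma_n\mu_n^s$ with $\mu_n>0$,
Lemma~\ref{lem:ram} and Fourier inversion give
\begin{equation}\label{eq:finite}
 \int_0^\infty Z(s)\frac{x^s}{\Gamma(s)}\md s
 =x\sum\gamma_n\mu_n\e^{\mu_nx}
 +\frac1{2\pi}\int_\R Z(i\xi)\hat\rho(\xi)x^{i\xi}\md\xi.
\end{equation}
We apply this to $Z(s)=\beta_N(\kappa s)$, where
\begin{align*}
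 \beta_N(z)&=\sum_{n<2N}(-1)^n(2n+1)^{-z}+\tfrac12(4N+1)^{-z}\\
 &=\frac12+\frac12\sum_{j<N}\bigl((4j+1)^{-z}-2(4j+3)^{-z}+(4j+5)^{-z}\bigr).
\end{align*}
For $\Re z>-1$ the $j$-th bracket is at most
$4|z(z+1)|(4j+1)^{-2-\Re z}$ in absolute value. So $\beta_N$ converges locally
uniformly to $\beta$ on this half plane. For $\Re z\geq0$ it is $O(1+|z|^2)$,
uniformly in $N$. By dominated convergence, \eqref{eq:finite} holds for
$Z(s)=\beta(\kappa s)$.

The functional equation of $\beta$ and the integral used in
Corollary~\ref{cor:volume} give
\[ \beta(z)=\cos\frac{\pi z}2\int_0^\infty\frac{t^{-z}\md t}{2\cosh(\pi t/2)}
 \qquad(\Re z<1). \]
Substituting $t=\e^{v/\kappa}$, we get
$\beta(i\kappa\xi)=\cosh(\pi\kappa\xi/2)\hat H(\xi)$. Finally
$2\e^{-\pi|\xi|}\cosh(\pi\kappa\xi/2)=\e^{-a|\xi|}+\e^{b|\xi|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
If $\kappa<2$, then $b<0$ and $2R=Q*C_a+Q*C_{-b}$. If $\kappa=2$, then
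$2R=Q*C_a+Q$. In both cases $F_\kappa(x)=I_\kappa(x)-R(\log x)/x$ is a
parametric integral in $\Rexp$ by Corollary~\ref{cor:volume}.

Let $\kappa>2$, so that $0<b<\pi\kappa/2$. Then $H$ is holomorphic near the
strip $|\Im v|\leq b$. There it is bounded by
$C\e^{\Re v/\kappa}\exp(-c\,\e^{\Re v/\kappa})$ with constants $C,c>0$. For
real $v$ let $H_b(v)=\Re H(v+ib)$, and put $\Omega=G*H_b$. Shifting the line of
integration gives
\begin{equation}\label{eq:laplace}
 \int_\R\Omega(u)\e^{zu}\md u=\Gamma(1+z)\cos(bz)\int_\R H(v)\e^{zv}\md v
 \qquad(\Re z\geq0),
\end{equation}
with absolute convergence. In particular
$\hat\Omega(\xi)=\hat Q(\xi)\cosh(b\xi)$. We have
$\e^{b|\xi|}=2\cosh(b\xi)-\e^{-b|\xi|}$, hence $2R=Q*C_a-Q*C_b+2\Omega$. So
\[ V_\kappa(x)=I_\kappa(x)-\frac{(Q*C_a-Q*C_b)(\log x)}{2x} \]
is a parametric integral in $\Rexp$ with
\[ V_\kappa(x)-F_\kappa(x)=\Omega(\log x)/x. \]

For $s\geq0$ the function $\e^{su}\Omega(u)$ is the convolution of a bounded and
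an integrable function. This gives the decay. As $\hat\Omega=\hat G\hat H_b$
decays exponentially, $\Omega$ is analytic with bounded derivatives. It is not
identically zero, by \eqref{eq:laplace} at $z=0$. Suppose that
$\pm\Omega\geq0$ on $[u_0,\infty)$. Then there is $c>0$ such that for all
$s>0$,
\[ \pm\int_\R\Omega(u)\e^{su}\md u\geq c\,\e^{s(u_0+1)}
   -\e^{su_0}\int_\R|\Omega(u)|\md u. \]
The right hand side is positive for large $s$. But \eqref{eq:laplace} vanishes
at all positive zeros of $\cos(bs)$. So $\Omega$ changes sign at arbitrarily
large $u$.

Finally let $\kappa$ be rational with denominator $d>1$. The function
$F_\kappa$ satisfies \eqref{eq:asymp} with the positive exponents
$(2n+1)^{-\kappa}$. So does $V_\kappa$, because the difference has bounded
derivatives. The field generated by these exponents is algebraic and contains
the $d$-th root of every odd prime. It is ramified at infinitely many primes,
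hence not finitely generated. Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Arbitrary sets of exponents}\label{sec:supports}

For $y,\mu>0$ we put
\[ \psi(y)=\int_0^\infty\frac{\e^{-yt}\md t}{(1+t)^2},\qquad
 E(\mu)=\int_1^\infty\frac{\e^{-\mu u}\md u}{u^2}\in(0,1). \]
The function $\psi$ decreases from $1$ to $0$. Using
$1-\e^{-yt}\leq\sqrt{yt}$ for the second bound, we have
\begin{equation}\label{eq:psi}
 \psi(y)\leq\frac1y,\qquad1-\psi(y)\leq\frac\pi2\sqrt y.
\end{equation}

\begin{lemma}\label{lem:convolution}
Let $\Lambda\geq\mu_1>\mu_2>\dots>0$ and $\sum|c_m|<\infty$. There are
convergent series $h_1,h_2$ with exponents among the $\Lambda-\mu_m$ and a
continuous function $g$, definable in $(\Rexp,h_1,h_2)$, such that
\[ \Psi(x):=\sum_mc_m\psi(\mu_mx)=\int_0^1g(x,t)\md t\qquad(x\geq1). \]
\end{lemma}
\begin{proof}
For $x\geq1$ we have
\[ E(\mu)\e^{\mu x}-\int_1^x\frac{\e^{\mu(x-u)}\md u}{u^2}
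 =\int_x^\infty\frac{\e^{-\mu(u-x)}\md u}{u^2}=\frac{\psi(\mu x)}x. \]
Let $f_1(x)=\sum c_m\e^{\mu_mx}$ and $f_2(x)=\sum c_mE(\mu_m)\e^{\mu_mx}$. Both
are of the form \eqref{eq:series}. Summing over $m$ gives
\[ \Psi(x)=xf_2(x)-x\int_1^xf_1(x-u)\frac{\mathrm{d}u}{u^2}. \]
It remains to substitute $u=1+(x-1)t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:supports}]
(1) The set $S$ contains a strictly increasing sequence $\Lambda-\mu_m$ with
finite limit $\Lambda$. We choose numbers $x_j\geq j$ and indices
$m_1<m_2<\cdots$ by induction. First we take $x_j$ so large that
$\sum_{i<j}\psi(\mu_{m_i}x_j)<4^{-j}/3$. Then we take $m_j$ so large that
$\psi(\mu_{m_j}x_j)>2/3$. Let $c_{m_j}=(-4)^{-j}$, and let all other $c_m$
vanish. The terms with $i>j$ contribute at most $4^{-j}/3$ to $|\Psi(x_j)|$.
Hence $(-1)^j\Psi(x_j)>0$ for all $j$, and Lemma~\ref{lem:convolution} gives
the claim.

(2) We take $\Lambda=1$, $\mu_m=\e^{-m}$, $T_m=\varphi(\log m)/m^2$ and
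$c_m=T_m-T_{m+1}$. Summation by parts gives
$\Psi(\e^u)=\sum_{m\geq1}T_mw_m(u)$ with
\[ w_1(u)=\psi(\e^{u-1}),\qquad
 w_m(u)=\psi(\e^{u-m})-\psi(\e^{u-m+1})\quad(m\geq2). \]
These weights are positive and have sum $1$. For $u\geq1$ the bounds
\eqref{eq:psi} give $w_m(u)\leq3\e^{-|u-m|/2}$. In
\[ u^2\Psi(\e^u)-\varphi(\log u)
 =\sum_{m\geq1}w_m(u)\Bigl(\frac{u^2}{m^2}\varphi(\log m)-\varphi(\log u)\Bigr) \]
the terms with $|m-u|>\sqrt u$ contribute $O(u^2\e^{-\sqrt u/2})$. For the other
terms the bracket tends to $0$ uniformly as $u\to\infty$, since $\varphi$ is
bounded and uniformly continuous. With $u=\e^v$ we obtain
$\e^{2v}\Psi(\exp\e^v)=\varphi(v)+o(1)$. By Lemma~\ref{lem:convolution} the left
hand side is an integral of the required form.
\end{proof}

\section{Conclusion}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Corollary~\ref{cor:volume}.

For (2), note that $0$ is the only accumulation point of the numbers
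$\mu_{m,n}$. So their distinct values form a decreasing sequence, and $F$
satisfies \eqref{eq:asymp} with positive exponents and positive coefficients.
By Proposition~\ref{prop:periodic}(1), the function $V$ is analytic and has the
same expansion. The field generated by the exponents contains the square roots
of all primes, so it is not finitely generated. By Theorem~\ref{thm:crit}, the
structure $(\Ranexp,V)$ is o-minimal.

For (3), we work in $(\R,+,\cdot,V,h)$. We have $V(x)\sim\frac12\e^{x/2}$ as
$x\to\infty$. Therefore
\[ \e^t=\lim_{x\to\infty}\frac{V(x+2t)}{V(x)} \]
is a definable function of $t$. Then $F$ and
$W(u)=2^u(V(2^u)-F(2^u))$ for $u\geq0$ are definable. A periodic function that
tends to $0$ vanishes identically. So Proposition~\ref{prop:periodic}(2) gives
\[ \Z=\Bigl\{t\in\R\Bigm|\lim_{u\to\infty}\bigl(W(u+t)-W(u)\bigr)=0\Bigr\}.
 \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
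An o-minimal expansion of $\Rstar$ defines $h$ but not $\Z$. By
Theorem~\ref{thm:main}(3) it does not define $V$. Together with
Theorem~\ref{thm:main}(1) this proves (1). Together with
Theorem~\ref{thm:known} it proves (3).

A structure that defines all of its own volume functions defines
$\log x=\int_1^x\mathrm{d}t/t$, and hence $\exp$. It then defines all volume
functions of $\Rexp$. So (2) follows from (1).
\end{proof}

\end{document}
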